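\documentclass[11pt,reqno]{amsproc}
\usepackage[margin=1.0in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Dd}{\mathbb{D}}
\newcommand{\pa}{\partial}
\newcommand{\ve}{\varepsilon}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cW}{\mathcal{W}}
\let\div\relax
\DeclareMathOperator{\div}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\Curl}{Curl}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{defi}{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\title{On non-axisymmetric plasma equilibria in an axisymmetric torus}
\author{Claude}
\date{Autonomous unpublished manuscript}

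\begin{document}

\begin{abstract}
We prove that a smooth plasma equilibrium with nested pressure surfaces need not share the
rotational symmetry of its vessel. In every round solid torus of sufficiently large aspect ratio
we construct non-axisymmetric solutions of the magnetohydrostatic (steady Euler) equations whose
field vanishes nowhere, whose pressure surfaces are nested tori filling the domain, and whose
field lines are dense in these tori. Each has the same boundary, toroidal flux, pressure profile
and rotational transform as an axisymmetric solution, so these data do not determine the
equilibrium. The solutions bifurcate from a Grad--Shafranov branch at infinitely many values of
the pressure. The proof uses a magnetic well to control the small divisors and reduces the
energy to a function of finitely many variables.
\end{abstract}

\maketitle

\section{Introduction}

A magnetic field $B$ and a pressure $p$ form a magnetohydrostatic (MHS) equilibrium in a smooth
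bounded region $T\subset\R^3$ when
\begin{alignat}{2}
 \curl B\times B&=\nabla p,\qquad \div B=0, &&\qquad\text{in } T,\label{mhs}\\
 B\cdot\hat n&=0, &&\qquad\text{on }\pa T.\label{bc}
\end{alignat}
The same system governs a steady ideal fluid with velocity $B$ and Bernoulli function $-p$.
For magnetic confinement one takes $T$ to be a solid torus and asks that the level sets of $p$
be tori nested around a closed curve, the magnetic axis. Since the work of Kruskal and Kulsrud
\cite{KK58}, such an equilibrium has been specified by its boundary, its toroidal flux, and the
pressure and rotational transform on each torus.

To describe this class, let $\Dd$ be the closed unit disk and let $Q=\Dd\times(\R/2\pi\mathbb Z)$
have coordinates $(y,\varphi)$, $y=re^{i\theta}$. Given $\iota\in\R$, put
\[
 \psi=\tfrac12|y|^2,\qquad \omega=\pa_\varphi+\iota\,\pa_\theta .
\]

\begin{defi}
A solution $(B,p)$ of \eqref{mhs}--\eqref{bc} is a \emph{nested equilibrium with data $(\iota,P)$},
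where $P\in C^\infty([0,\frac12])$, if there is a $C^\infty$ diffeomorphism
$X:Q\to\overline T$ such that
\begin{equation}\label{ansatz}
 B=X_*(\omega/J),\qquad p\circ X=P(\psi),\qquad J=|\det dX|.
\end{equation}
We call $X$ \emph{axisymmetric} if $X(y,\varphi)=(R(y)\cos\varphi,R(y)\sin\varphi,Z(y))$.
\end{defi}

The field \eqref{ansatz} has no zeros. The torus labelled by $\psi$ encloses the toroidal flux
$2\pi\psi$ and has rotational transform $\iota$. If $\iota$ is irrational, every field line off
the axis is dense in its torus. If $P'<0$, the pressure is largest on the axis and has no other
critical points in $\overline T$.

The vessel of a tokamak is a solid of revolution. Its equilibria are usually found by assuming
that $B$ is axisymmetric as well, which reduces \eqref{mhs} to the Grad--Shafranov equation.
In two-dimensional settings there are theorems that justify assumptions of this kind: steady flows
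without stagnation points inherit the symmetry of their container \cite{HN23,CDG21a}.
In three dimensions, computations point the other way. Garabedian \cite{Ga06} reported
three-dimensional equilibria in axisymmetric tokamaks, and Cooper, Graves, Pochelon, Sauter and
Villard \cite{C10} computed states with an axisymmetric boundary and a helical core; see
\cite{P26} for multiple numerical solutions in stellarators. These computations impose nested
surfaces, and do not show that a smooth solution exists. Indeed, Grad \cite{Gr67} argued that
resonances should prevent this in the absence of symmetry. This leaves the following problem.
\vspace{2mm}

\noindent\textbf{Problem:} \textit{Does a solid torus of revolution carry a smooth equilibrium
whose pressure surfaces are nested tori filling the domain, but which is not axisymmetric?
Can it have the same data as an axisymmetric equilibrium?}
\vspace{2mm}

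The condition on the pressure is essential, since without it one could place a compactly
supported solution \cite{Gav19} anywhere in $T$. Non-symmetric equilibria have long been known
with closed field lines and a reflection symmetry \cite{Lo70}, or with pressure jumps
\cite{BL96}; see \cite{DEG25} for deformed periodic cylinders. Smooth counterexamples to Grad's
conjecture were recently found by G\'omez-Serrano, Liehr and Taylor \cite{GLT26} and Landreman
\cite{La26}, and then with trivial symmetry group and in every knot type \cite{LS26,EPP26}.
In these four works the domain is produced together with the solution, and is itself not
axisymmetric. Whether the symmetry of an inner core propagates outward is discussed in \cite{QS26}.
Closest to our methods is the work of Nilsson, Wahl\'en and Weber \cite{NWW26}. They construct
flows with a constant Diophantine transform in a periodic slab with a prescribed non-flat wall,
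as well as bifurcating water waves, and announce a toroidal version of the first result. Their
solutions of the wall problem have exactly the translation symmetries of the wall. To our
knowledge the Problem has remained open. We answer both of its questions affirmatively.

The idea is as follows. We keep $\omega$ and $P$ fixed and regard the metric induced by $X$ on $Q$
as the unknown. Equilibria are then critical points of an energy, and we look for a bifurcation
from an axisymmetric branch. The difficulty is that the second variation is not elliptic: bending
the field lines in the mode $e^{i(m\theta-n\varphi)}$ costs an amount proportional to the small
divisor $(m\iota-n)^2$. At zero pressure, the gradient of the current overcomes this cost for
nearly resonant modes, and we show that the Morse index is infinite. On the other hand, a thin
tokamak with $0<\iota<1$ has a magnetic well. In a well, any small pressure gradient makes the
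second variation coercive up to a compact term, and so makes the index finite. The index must
therefore jump infinitely often as the pressure is lowered to zero, and each jump produces
non-axisymmetric solutions.

Throughout we assume that $\iota$ is Diophantine: for some $\gamma_0>0$ and some integer $\tau\ge1$,
\begin{equation}\label{dio}
 |m\iota-n|\ge\gamma_0(|m|+|n|)^{-\tau},\qquad (m,n)\in\mathbb Z^2\setminus\{0\}.
\end{equation}
Our first result is a bifurcation criterion, valid for any cross-section and aspect ratio. It
uses three hypotheses (\textbf{H1})--(\textbf{H3}) on the second variation, stated in \S\ref{sec:proof}.

\begin{theorem}\label{thm:general}
Let $T$ be a smooth solid torus of revolution and let $\iota$ satisfy \eqref{dio}. For $\mu$ near
$\mu_*>0$, let $(B_\mu,p_\mu)$ be nested equilibria in $T$ with data $(\iota,\mu P)$, given by
axisymmetric maps $X_\mu$ depending smoothly on $\mu$. Assume {\rm(\textbf{H1})--(\textbf{H3})}
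at $\mu_*$. Then for every sufficiently small $t>0$ there are a number $\mu(t)$ and a nested
equilibrium $(B^t,p^t)$ in $T$ with data $(\iota,\mu(t)P)$ such that neither $B^t$ nor $p^t$ is
axisymmetric, and
\begin{equation}\label{amplitude}
 \int_T\big(p_{\mu(t)}-p^t\big)\,dx=\mu(t)\,t^2 .
\end{equation}
As $t\to0$, we have $\mu(t)\to\mu_*$ and $(B^t,p^t)\to(B_{\mu_*},p_{\mu_*})$ in $C^\infty(\overline T)$.
\end{theorem}

We verify the hypotheses in the round tori $T_\ve=\{(R-\ve^{-1})^2+Z^2<1\}$, for transforms which
also satisfy
\begin{equation}\label{res}
 \inf\{\,m(n-m\iota)\ :\ m,n\in\mathbb Z,\ m\ge1,\ n>m\iota\,\}=0 .
\end{equation}
If $\iota=[0;a_1,a_2,\dots]$, then \eqref{res} holds as soon as $a_2,a_4,a_6,\dots$ is unbounded.
Thus almost every $\iota$ satisfies both \eqref{dio} and \eqref{res}. An example is $\iota=e-2$.

\begin{theorem}\label{thm:main}
Let $\iota\in(0,1)$ satisfy \eqref{dio} and \eqref{res}, and let $P\in C^\infty([0,\frac12])$
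satisfy $P'<0$. There are $\ve_0,\mu_0>0$ such that for every $0<\ve<\ve_0$ the following holds.
The torus $T_\ve$ carries a smooth family of axisymmetric nested equilibria with data
$(\iota,\mu\ve^2P)$, $0\le\mu\le\mu_0$, and there is a sequence $\mu_0>\mu_1>\mu_2>\cdots\to0$ such
that Theorem \ref{thm:general} applies to this family at every $\mu_*=\mu_k$, $k\ge1$.

In particular, $T_\ve$ carries uncountably many pairwise non-congruent nested equilibria with no
continuous Euclidean symmetry and with $\nabla p\ne0$ off the magnetic axis. Each of them has the
same data as an axisymmetric equilibrium in $T_\ve$.
\end{theorem}

\begin{remark}
The theorem concerns equilibria with constant transform which are close to the axisymmetric
branch, and the bifurcations occur at low pressure, $\mu_k=O(\ve^2)$. We do not claim that the
solutions depend continuously on $t$. We also make no claim about the smoothness of the sheared,
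large-amplitude states computed in \cite{Ga06,C10}.
\end{remark}

\section{Proof of Theorems \ref{thm:general} and \ref{thm:main}}\label{sec:proof}

We first set up the variational problem and state the three facts about it that the proof uses.
They are proved in Appendices \ref{app:identities} and \ref{app:linear}.

A vector field on $Q$ is \emph{planar} if it has no $\pa_\varphi$ component. For planar vectors we
write $a^\perp=(-a_2,a_1)$ and $a\wedge b=a^\perp\cdot b$. On $Q$, the operators $\nabla,\div,\curl$
act in $y$ only, while $\Curl$ and $\times$ are the usual coordinate operations in
$(y_1,y_2,\varphi)$. Unmarked integrals are over $Q$ with respect to $dy\,d\varphi$, $\|\cdot\|$ is
the $L^2$ norm, and a prime denotes $d/d\psi$.

The two-torus acts on $Q$ by shifting $\theta$ and $\varphi$, and hence acts on functions and
planar fields. We write $\av{\cdot}$ for the average over this action and $D$ for the Lie
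derivative along $\omega$. On the Fourier component of type $e^{i(m\theta-n\varphi)}$, $D$ is
multiplication by $i(m\iota-n)$. We let $D^{-1}$ be its inverse for $(m,n)\neq0$, and zero on the
average. The operator $D$ is skew-adjoint and commutes with $\nabla,\div,\curl,\perp$ and with
functions of $\psi$. We use the following spaces of smooth planar fields:
\[
 \cT=\{\eta:\ y\cdot\eta=0\text{ on }\pa Q\},\qquad
 \cY=\{\eta:\ \av{y^\perp\cdot\eta}=0\},\qquad \cX=\cT\cap\cY .
\]
Every element of $\cT$ is the sum of an element of $\cX$ and a field $\gamma(\psi)y^\perp$. The
latter generates a \emph{twist} $(y,\varphi)\mapsto(e^{i\gamma(\psi)}y,\varphi)$. Composing $X$ with
a twist changes neither $B$ nor $p$.

Let $X:Q\to\overline T$ be any diffeomorphism, let $g$ be the pullback of the Euclidean metric,
and set $G=g/J$. Define $B$ by \eqref{ansatz} and let $p=\mu P(\psi)$. Then $B$ is
divergence-free and tangent to $\pa T$. Given smooth one-forms $\alpha_1,\dots,\alpha_d$ on
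$\overline T$ and $c\in\R^d$, we consider
\begin{equation}\label{energy}
 W(X,c,\mu)=\int\Big(\tfrac12G(\omega,\omega)-pJ\Big)+\tfrac12|\ell(X)-c|^2,\qquad
 \ell_i(X)=\int X^*\alpha_i(\omega)=\int_T\alpha_i(B)\,dx .
\end{equation}
The first term is the classical energy $\int_T(\frac12|B|^2-p)\,dx$. The second is a penalty
which we will remove at the end. Put
\begin{equation}\label{Edef}
 \beta=G\omega+\sum_i(\ell_i-c_i)X^*\alpha_i,\qquad j=\Curl\beta,\qquad \kappa=j^\varphi,\qquad
 E=Jp'y+(j-\kappa\omega)^\perp .
\end{equation}
The planar field $E$ consists of the $y$-components of the one-form $J\,dp-j\times\omega$, and this
form annihilates $\omega$. When $\ell(X)=c$, $\beta$ is the pullback of the one-form dual to $B$
and $j\times\omega/J$ represents $\curl B\times B$. Therefore
\begin{equation}\label{equiv}
 E=0\ \text{ and }\ \ell(X)=c\qquad\Longrightarrow\qquad (B,p)\text{ is a nested equilibrium with data }(\iota,\mu P).
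\end{equation}

To a displacement $\eta\in\cT$ we attach
\[
 w=D\eta,\qquad s=\div\eta,\qquad u=y\cdot\eta,\qquad U=(w,s,u),\qquad b=w-s\omega ,
\]
and tildes denote the same quantities for a second displacement $\tilde\eta$. All of them vanish
for $\eta=\gamma(\psi)y^\perp$. Note that $Du=y\cdot w$ and $Ds=\div w$. With $N=D^{-1}J$ and
$\lambda=\av\kappa$, define
\begin{align}
 \mathfrak q(U,\tilde U)&=G(b,\tilde b)+p'\tilde u\,(Js-w\cdot\nabla N)
   +p'u\,(J\tilde s-\tilde w\cdot\nabla N)+p'\av{J}'u\tilde u,\label{density}\\
 q(\eta,\tilde\eta)&=\int\mathfrak q(U,\tilde U)+\int\lambda\,\tilde\eta\wedge w,\label{qdef}\\
 \hat q(\eta,\tilde\eta)&=q(\eta,\tilde\eta)+L\eta\cdot L\tilde\eta,\qquad
 (L\eta)_i=\int X^*\alpha_i(b).\label{qhat}
\end{align}
These forms are symmetric, and we abbreviate $q(\eta)=q(\eta,\eta)$. At an equilibrium, $q$ is the
energy integral of \cite{BFKK58} without its compressional term, written in flux coordinates;
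compare \cite{GJ62,NWW26}. We need it also away from equilibria.

\begin{lemma}\label{lem:var}
We have $E\in\cY$. Let $X$ vary through $X\circ\Phi_t$, where the $\Phi_t$ are diffeomorphisms of $Q$
preserving $\varphi$, with $\Phi_0={\rm id}$ and $\dot\Phi_0=\eta$. Then at $t=0$,
$\dot\ell=L\eta$, $\dot W=\int E\cdot\eta$, and for all $\tilde\eta\in\cT$,
\begin{equation}\label{secondvar}
 \int\dot E\cdot\tilde\eta=\hat q(\eta,\tilde\eta)+\int\mathcal R(E,\eta)\cdot\tilde\eta,\qquad
 \mathcal R(E,\eta)=\eta\cdot\nabla E+\sum_kE_k\nabla\eta_k-(D^{-1}\div E^\perp)\,w^\perp .
\end{equation}
If instead $X$ is fixed and $c$ varies with velocity $z$, then
$\int\dot E\cdot\tilde\eta=-z\cdot L\tilde\eta$.
\end{lemma}

Let $H$ be the completion of $\cX$ in the norm $\|\eta\|_H=\|U\|$.

\begin{lemma}\label{lem:H}
The elements of $H$ are distributions, and $\eta\in H$ is determined by $b$. For every smooth
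$\lambda(\psi)$, the form $\int\lambda\,\tilde\eta\wedge w$ extends to a compact form on $H$, of norm
$\lesssim\|\lambda\|_\infty+\|\lambda'\|_\infty$. Moreover
\begin{equation}\label{helbound}
 \Big|\int\lambda\,\eta\wedge w\Big|\lesssim
 \big(\|\lambda\|_\infty\|s\|+\|\lambda'\|_\infty\|u-\av u\|\big)\|w\| .
\end{equation}
\end{lemma}

Let $q_\mu$ be the form \eqref{qdef} at $X_\mu$, with no penalty. Our hypotheses are the following.
\vspace{2mm}

\noindent Hypothesis 1 (\textbf{H1}): At $\mu=\mu_*$, the quadratic form $\mathfrak q(U,U)$ on
$\R^4$ is positive definite at every point of $Q$.
\vspace{2mm}

\noindent Hypothesis 2 (\textbf{H2}): $q_{\mu_*}(\eta)>0$ for every nonzero $\eta\in H$ independent
of $\varphi$.
\vspace{2mm}

\noindent Hypothesis 3 (\textbf{H3}): The kernel of $q_{\mu_*}$ in $H$ is nontrivial, and
$\pa_\mu q_\mu|_{\mu=\mu_*}$ is positive definite on it.
\vspace{2mm}

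If $p'<0$, then (\textbf{H1}) requires $\av J'<0$, which is the classical magnetic well condition.
Conversely, given a well, (\textbf{H1}) holds for small negative $p'$. By Lemma \ref{lem:H}, it
makes $q_{\mu_*}$ the sum of a coercive form and a compact one. All of the small divisor analysis
is contained in the next statement.

\begin{prop}\label{prop:solve}
Let $X_\mu$ be as in Theorem \ref{thm:general}. Suppose that $\ell(X_\mu)=0$ for all $\mu$ and that
$\hat q$ is coercive on $H$ at $(X_{\mu_*},0,\mu_*)$. Then for $(c,\mu)$ near $(0,\mu_*)$ there are
diffeomorphisms $X(c,\mu)=X_\mu\circ\Phi(c,\mu)$ which solve $E=0$. Here $\Phi(c,\mu)$ preserves
$\varphi$, is smooth jointly in all variables, and $\Phi(0,\mu)={\rm id}$.
\end{prop}

\begin{proof}[Proof of Theorem \ref{thm:general}]
\textbf{Step 1: Choice of the penalty.} Take a sequence of smooth one-forms $\alpha_i$ on
$\overline T$ which have zero average under rotations about the $Z$-axis and are $L^2$-dense among
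such forms. We claim that, at $X=X_{\mu_*}$, the form
\[
 q_{\mu_*}(\eta)+d\sum_{i\le d}\Big(\int X^*\alpha_i(b)\Big)^2
\]
is coercive for some $d$. If not, there are unit vectors $\eta_d\in H$ at which it is at most $1/d$.
Pass to a subsequence converging weakly to some $\eta$. As $q_{\mu_*}$ is bounded,
$\int X^*\alpha_i(b)=0$ for all $i$. Thus $b$, and with it $\eta$, is independent of $\varphi$. Weak
lower semicontinuity gives $q_{\mu_*}(\eta)\le0$, so $\eta=0$ by (\textbf{H2}). The compact part of
$q_{\mu_*}(\eta_d)$ then tends to zero, and (\textbf{H1}) gives $\liminf q_{\mu_*}(\eta_d)>0$.
This is a contradiction.

Fix such a $d$ and use $\sqrt d\,\alpha_1,\dots,\sqrt d\,\alpha_d$ in \eqref{energy}. Then
\begin{equation}\label{ellzero}
 \ell(X)=0\quad\text{whenever $B$ is axisymmetric},
\end{equation}
and Proposition \ref{prop:solve} applies.
\vspace{2mm}

\noindent\textbf{Step 2: The reduced energy.} Let $\cW(c,\mu)=W(X(c,\mu),c,\mu)$. Since $E=0$,
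Lemma \ref{lem:var} gives
\begin{equation}\label{reduced}
 \nabla_c\cW=c-\ell(X(c,\mu)),\qquad \pa_\mu\cW=-\frac1\mu\int_Tp\,dx .
\end{equation}
In particular $\nabla_c\cW(0,\mu)=0$. Let $M(\mu)=\nabla_c^2\cW(0,\mu)$ and $z\in\R^d$. Let
$\eta\in\cX$ be the derivative of $\Phi(tz,\mu)$ at $t=0$, with its twist part removed.
Differentiating $E=0$ and \eqref{reduced} gives
\[
 \hat q(\eta,\cdot)=z\cdot L(\cdot),\qquad M(\mu)z=z-L\eta .
\]
For $\mu$ near $\mu_*$ the form $\hat q$ is coercive, so the first equation determines $\eta$ in $H$ and
\begin{equation}\label{schur}
 z\cdot M(\mu)z=\min_{\tilde\eta\in H}\big(q_\mu(\tilde\eta)+|L\tilde\eta-z|^2\big),
\end{equation}
with the minimum attained at $\eta$. The same two equations show that $L$ maps $\ker q_\mu$
bijectively onto $\ker M(\mu)$. If $z=L\eta$ with $\eta\in\ker q_{\mu_*}$, then differentiating
\eqref{schur} at $\mu_*$ gives $z\cdot\pa_\mu M\,z=\pa_\mu q_\mu(\eta)$, because $L\eta-z=0$. By
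(\textbf{H3}), the kernel of $M_*=M(\mu_*)$ is nontrivial and $\dot M=\pa_\mu M(\mu_*)$ is positive
definite on it.
\vspace{2mm}

\noindent\textbf{Step 3: Bifurcation.} We now use the gradient structure, as in the classical
theorem of B\"ohme \cite{Bo72}. The function
\[
 \Psi_t(z,\mu)=t^{-2}\big(\cW(tz,\mu)-\cW(0,\mu)\big)-\mu
\]
extends smoothly to $t=0$, where $\Psi_0=\frac12z\cdot M(\mu)z-\mu$. The nonempty compact manifold
\[
 \Sigma=\{(z,\mu_*):\ M_*z=0,\ z\cdot\dot Mz=2\}
\]
consists of critical points of $\Psi_0$. Suppose $(\dot z,\dot\mu)$ is in the kernel of the Hessian
of $\Psi_0$ at a point of $\Sigma$. Then $M_*\dot z+\dot\mu\dot Mz=0$, and the scalar product with $z$
gives $\dot\mu=0$. Hence $M_*\dot z=0$, and the remaining equation reads $\dot z\cdot\dot Mz=0$. So
the kernel is the tangent space of $\Sigma$.

By the implicit function theorem, for small $t$ the points of a tubular neighborhood of $\Sigma$ at
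which the normal derivatives of $\Psi_t$ vanish form a graph over $\Sigma$, which tends to $\Sigma$ as
$t\to0$. A minimum point $(z(t),\mu(t))$ of $\Psi_t$ on this graph is a critical point of $\Psi_t$.
Put $c=tz(t)\neq0$. By \eqref{reduced}, $\nabla_z\Psi_t=0$ says that $\ell(X(c,\mu(t)))=c$, and
$\pa_\mu\Psi_t=0$ is \eqref{amplitude}. By \eqref{equiv}, $X(c,\mu(t))$ defines a nested equilibrium
$(B^t,p^t)$. It has the stated limit, and $B^t$ is not axisymmetric by \eqref{ellzero}.
\vspace{2mm}

\noindent\textbf{Step 4: The pressure.} Suppose $p=p^t$ were axisymmetric, and let $S$ be a regular
level surface. Such surfaces fill $\overline T$ minus the axis, since (\textbf{H1}) forces $p'\ne0$.
By \eqref{mhs}, the one-form dual to $B=B^t$ is closed on $S$ and $\div_S(B/|\nabla p|)=0$. A rotated
copy $\check B$ of $B$ has the same two properties and the same periods. Thus $B-\check B=\nabla_Sf$
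with $\div_S(\nabla_Sf/|\nabla p|)=0$, so $f$ is constant. Then $B$ is axisymmetric, contrary to
Step 3.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Lemma \ref{lem:branch} and Proposition \ref{prop:hyp} provide the family and the sequence $\mu_k$.
We apply Theorem \ref{thm:general} with $\ve^2P$ in place of $P$. The only continuous symmetries
of $T_\ve$ are the rotations about the $Z$-axis, so the solutions have no continuous symmetry. The
oscillation of $p^t$ determines $\mu(t)$, and then \eqref{amplitude} determines $t$. Hence
different values of $t$ give non-congruent equilibria.
\end{proof}

\appendix

\section{Equilibria satisfying the hypotheses}\label{app:example}

Fix $\iota$ and $P$ as in Theorem \ref{thm:main}. Constants in this appendix are independent of
$\ve$ and $\mu$. We take $X$ axisymmetric with $(R,Z)=(\ve^{-1}+Y_1,Y_2)$, where $Y$ is a
diffeomorphism of $\Dd$, and $p=\mu\ve^2P(\psi)$. With $\rho=1+\ve Y_1$,
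\[
 g=|dY|^2+\ve^{-2}\rho^2d\varphi^2,\qquad \hat J:=\ve J=\rho\det\nabla Y .
\]
We look for $Y$, a constant $C_0$ and a function $F(\psi)$ such that, with
$C=C_0-\ve^2\int_0^\psi F$,
\begin{equation}\label{GS}
 C\det\nabla Y-\rho=0,\qquad
 \iota^2\curl\big(C\rho^{-2}\,\pa_\theta Y\cdot dY\big)+\mu P'\rho^2/C-F=0 .
\end{equation}
Here $\pa_\theta$ acts on Cartesian components. The first equation gives $\hat J=\rho^2/C$ and
\[
 \beta=\ve\iota\,C\rho^{-2}\,\pa_\theta Y\cdot dY+\ve^{-1}C\,d\varphi,\qquad
 \kappa=\ve\iota\curl\big(C\rho^{-2}\,\pa_\theta Y\cdot dY\big).
\]
Thus $E=(Jp'+\ve^{-1}C'+\iota\kappa)y$, which vanishes by the second equation. The system
\eqref{GS} is the Grad--Shafranov equation with prescribed transform. We solve it by the method of
\cite{CDG21a,CDG21b}, in which the flux surfaces are deformed and a profile is chosen to meet a
solvability condition. Axisymmetric equilibria with constant rational transform are constructed
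in \cite{PS26}.

We parametrize diffeomorphisms of $\Dd$ close to the identity by
\begin{equation}\label{chart}
 \Phi_\eta=(1-|\eta|^2)^{1/2}\,y+\eta .
\end{equation}
At each $y$, the map $\eta\mapsto\Phi_\eta$ is a local diffeomorphism near $0$. For $|y|=1$ we have
$|\Phi_\eta|^2=1+2(1-|\eta|^2)^{1/2}\,y\cdot\eta$. So for $\eta$ small in $C^1$, $\Phi_\eta$ is a
diffeomorphism of $\Dd$ exactly when $\eta\in\cT$. Also $y^\perp\cdot\Phi_\eta=y^\perp\cdot\eta$.

\begin{lemma}\label{lem:branch}
For $(\ve,\mu)$ near $(0,0)$, the system \eqref{GS} has a solution which is smooth in
$(\ve,\mu,y)$, with $Y={\rm id}$ and $C=1$ at $\ve=0$. Put $\hat\lambda=\lambda/\ve$. Then $\hat\lambda$,
$\ve^{-2}\av{\hat J}'$ and $\ve^{-2}\hat\lambda'$ are smooth in $(\ve,\mu,y)$, and at $\ve=\mu=0$,
\begin{equation}\label{coeffs}
 \ve^{-2}\av{\hat J}'=-2(1-\iota^2)<0,\qquad
 \ve^{-2}\hat\lambda'=\iota\big(\tfrac{29}4-4\iota^2\big)>0 .
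\end{equation}
\end{lemma}

\begin{proof}
\textbf{Step 1: A Banach algebra of smooth functions.} Write $P'(\psi)=\sum f_n$, where $f_n$ is a
polynomial in $y$ of degree at most $n$ and $\|f_n\|_{H^2(\Dd)}$ decays faster than any power of
$n$. Choose $N_k\geq 2^k$ inductively, so large that $\Pi_n=\prod_k(1+n/N_k)$ satisfies
$\sum\Pi_n\|f_n\|_{H^2}<\infty$. Let $\cA$ be the space of all sums $\sum f_n$ of polynomials with
$\deg f_n\le n$ and $\sum\Pi_n\|f_n\|_{H^2}<\infty$, normed by the infimum of the last sum. It is a
Banach algebra, since $\Pi_{n+n'}\le\Pi_n\Pi_{n'}$. It embeds in $C^\infty(\Dd)$ by Markov's
inequality, since $\Pi_n$ grows faster than any power of $n$.

An operator which is bounded on $H^2$ and raises the degree of polynomials by a bounded amount is
bounded on $\cA$. This applies to $\av\cdot$, to $\pa_\theta^{-1}$ and to
$F\mapsto\int_0^\psi\av F$. It also applies to the map $(\div\eta,\curl\eta)\mapsto(\eta,\nabla\eta)$
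on tangent fields, because the Dirichlet and Neumann problems on the disk with polynomial data
have polynomial solutions, of degree larger by at most two.
\vspace{2mm}

\noindent\textbf{Step 2: Existence.} Let $\cA_1$ be the algebra $\{f\in\cA:\pa_\theta f\in\cA\}$.
Put $Y=\Phi_\eta$, where $\eta\in\cX$ is independent of $\varphi$ and $\eta,\nabla\eta\in\cA_1$, and let
$F\in\cA$ be radial. Since
$\curl(a\,\pa_\theta Y\cdot dY)=\sum_k\nabla(a\,\pa_\theta Y_k)\wedge\nabla Y_k$, the left sides of
\eqref{GS} define a smooth map of $(\eta,C_0,F,\ve,\mu)$ into $\cA_1\times\cA$. For $\ve=0$ it
vanishes at $(\eta,C_0,F)=(0,1,2\iota^2+\mu P')$. At $\ve=\mu=0$ its derivative is
\[
 (\dot\eta,\dot C_0,\dot F)\mapsto(h_1,h_2),\qquad h_1=\div\dot\eta+\dot C_0,\qquad
 h_2=\iota^2\pa_\theta\curl\dot\eta+2\iota^2h_1-\dot F .
\]
This is an isomorphism. Indeed, $h_1$ determines $\dot C_0$ and $\div\dot\eta$, and the radial part of
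$h_2-2\iota^2h_1$ determines $\dot F$. The condition $\dot\eta\in\cY$ means $\av{\curl\dot\eta}=0$, so
$\curl\dot\eta=\iota^{-2}\pa_\theta^{-1}(h_2-2\iota^2h_1)\in\cA_1$. Finally
$\dot\eta,\nabla\dot\eta\in\cA_1$, since the div-curl system commutes with rotations.

The implicit function theorem gives a locally unique solution. The system is invariant under
$(\ve,\eta(y))\mapsto(-\ve,-\eta(-y))$, so $C_0$, $F$, $\av{\hat J}$ and $\hat\lambda$ are even in
$\ve$. At $\ve=0$ we have $\hat J=1$ and $\hat\lambda=2\iota$. Hence the two quotients are smooth.
\vspace{2mm}

\noindent\textbf{Step 3: Expansion.} Let $\mu=0$ and $Y=y+\ve\zeta+O(\ve^2)$. At first order,
\eqref{GS} reads $\div\zeta=y_1$ and $\pa_\theta\curl\zeta+2\div\zeta-6y_1=0$. Thus
$\curl\zeta=4y_2$ and, in complex notation,
\[
 \zeta=\tfrac18\big(1-6|y|^2+5y^2\big).
\]
In the rest of the proof we omit smooth errors of order $\ve^3$. We have
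\[
 \av\rho=1+\ve^2\big(\tfrac18-\tfrac32\psi\big),\qquad
 \av{\rho^2}=1+\ve^2\big(\tfrac14-2\psi\big),\qquad C=C_0-2\ve^2\iota^2\psi,
\]
where $C_0=1+O(\ve^2)$. Since $\av{\hat J}=\av{\rho^2}/C$, this gives the first value in \eqref{coeffs}.

By Stokes' theorem, $\hat\lambda=\iota I'$ with $I=C\av{\rho^{-2}|\pa_\theta Y|^2}$. Let $\equiv$
denote equality up to constant multiples of $\ve^2\psi$. We split
$\av{\rho^{-2}|\pa_\theta Y|^2}$ into three parts:
\begin{align*}
 \av{Y\wedge\pa_\theta Y}&=2\int_0^\psi\av\rho/C\equiv2\psi+\ve^2\big(2\iota^2-\tfrac32\big)\psi^2,\\
 \av{|\pa_\theta Y|^2-Y\wedge\pa_\theta Y}&=\sum_m(m^2-m)|\hat Y_m(r)|^2
   =2\ve^2\big(\tfrac58r^2\big)^2=\tfrac{25}8\ve^2\psi^2,\\
 \av{(\rho^{-2}-1)|\pa_\theta Y|^2}
   &=\big\langle\big(-2\ve y_1+\ve^2(3y_1^2-2\zeta_1)\big)\big(r^2+\tfrac52\ve r^2y_1\big)\big\rangle
   \equiv2\ve^2\psi^2 .
\end{align*}
The first line is the area formula, and $\hat Y_m$ are the Fourier coefficients of $Y_1+iY_2$ in
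$\theta$. Adding and multiplying by $C$ gives $I\equiv2\psi+\ve^2(\frac{29}8-2\iota^2)\psi^2$, which
is the second value in \eqref{coeffs}.
\end{proof}

\begin{prop}\label{prop:hyp}
If $\mu_0$ and then $\ve_0$ are small enough, and $0<\ve<\ve_0$, the family of Lemma
\ref{lem:branch} satisfies {\rm(\textbf{H1})} and {\rm(\textbf{H2})} for all $0<\mu\le\mu_0$. It
satisfies {\rm(\textbf{H3})} along a sequence $\mu_k\downarrow0$ with $\mu_1=O(\ve^2)$.
\end{prop}

\begin{proof}
We write $k_0,K$ for small and large positive constants. Let $\hat N=\ve N$. Then
$\hat N=(\iota\pa_\theta)^{-1}\hat J$ is $\ve$ times a smooth function of $(\ve,\mu,y)$, and
\[
 \ve^{-1}\mathfrak q(U,U)=\frac{|w\cdot\nabla Y-\iota s\,\pa_\theta Y|^2+\ve^{-2}\rho^2s^2}{\hat J}
 +2\mu P'u\,(\hat Js-w\cdot\nabla\hat N)+\mu P'\av{\hat J}'u^2 .
\]
The first term is comparable to $|w|^2+\ve^{-2}s^2$. The second is at most
$K\mu\ve|u|(|w|+\ve^{-1}|s|)$ in size. By \eqref{coeffs}, the third is at least $k_0\mu\ve^2u^2$. For
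small $\mu_0$ the second term is absorbed by the other two, which proves (\textbf{H1}).

Put $[\eta]^2=\|w\|^2+\ve^{-2}\|s\|^2$. Applying \eqref{helbound} to $\hat\lambda$ and to
$\pa_\mu\hat\lambda$, whose $\psi$-derivatives are $O(\ve^2)$, we find for $0\le\mu\le\mu_0$
\begin{align}
 \ve^{-1}q_\mu(\eta)&\ge k_0[\eta]^2+k_0\mu\ve^2\|u\|^2-K\ve^2\|u-\av u\|\,[\eta],\label{lower}\\
 \ve^{-1}\pa_\mu q_\mu(\eta)&\ge k_0\ve^2\|u\|^2-K[\eta]^2.\label{mono}
\end{align}
In \eqref{mono} we used $\pa_\mu(\mu P'\av{\hat J}')=P'\av{\hat J}'+O(\mu\ve^2)$, and Young's
inequality for the cross terms, which are $O(\ve\|u\|[\eta])$.

If $\eta$ is independent of $\varphi$, then $\|u-\av u\|\le\iota^{-1}\|Du\|\le\iota^{-1}\|w\|$, and
\eqref{lower} gives (\textbf{H2}). Next, suppose $\eta\ne0$ and $q_\mu(\eta)\le0$. Then \eqref{lower}
gives $[\eta]\le K\ve^2\|u\|$ and $\mu\le K\ve^2$, and \eqref{mono} gives $\pa_\mu q_\mu(\eta)>0$. So
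(\textbf{H3}) holds at every $\mu>0$ for which $q_\mu$ has a kernel.

It remains to show that such $\mu$ accumulate at $0$. For $\mu>0$, $q_\mu$ is coercive up to a
compact form. Its Morse index is therefore finite, and is locally constant where the kernel is
trivial. It suffices to prove that the index tends to infinity as $\mu\to0$. Let $V$ be any
finite-dimensional subspace of $C_c^\infty((0,1))$. For $a\in V$, $m\ge1$ and $\delta=n-m\iota>0$, set
\[
 \chi=a(r)\cos(m\theta-n\varphi),\qquad \eta=(\nabla\chi)^\perp\in\cX .
\]
Then $s=0$, $w=(\nabla D\chi)^\perp$, $u=ma\sin(m\theta-n\varphi)$ and
$D\chi=\delta a\sin(m\theta-n\varphi)$. By \eqref{helicity} below and \eqref{coeffs},
\[
 \ve^{-1}q_0(\eta)\le K\|w\|^2-\int\hat\lambda'\,u\,D\chi\le
 \big(K_V\,m^2\delta^2-k_0\ve^2\,m\delta\big)\|a\|^2 .
\]
By \eqref{res} we can choose $(m,n)$ so that the right side is negative for all $a\in V\setminus\{0\}$.
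By continuity, $q_\mu$ has index at least $\dim V$ for all small $\mu>0$.
\end{proof}

\section{Variational identities}\label{app:identities}

\begin{proof}[Proof of Lemma \ref{lem:var}]
We have $y^\perp\cdot E=j\cdot\nabla\psi$. Its average vanishes, because the flux of $\Curl\beta$
through each torus $\psi=\rm const$ is zero. Thus $E\in\cY$.

Let $\Omega=dy_1\wedge dy_2\wedge d\varphi$ and $\mathcal F=i_\omega\Omega$. The quantities $\ell$, $W$,
$\beta$ and the density-valued one-form
\[
 v\mapsto(J\,dp-j\times\omega)(v)\,\Omega=dp(v)\,{\rm vol}_g-d\beta\wedge i_v\mathcal F
\]
are built from $g$, $X^*\alpha_i$, $\mathcal F$ and $p$ without reference to coordinates. Replacing $X$
by $X\circ\Phi_t$ pulls back $g$ and $X^*\alpha_i$. Equivalently, we may keep these fixed, push
$\mathcal F$ and $p$ forward by $\Phi_t$, and pull back the result. Under the push-forward, the field
$\omega$ representing $\mathcal F$ changes at the rate $\Curl(\eta\times\omega)=b$, and $p$ changes at
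the rate $-p'u$. Since $\eta\times\omega$ is normal to $\pa Q$, every one-form $\vartheta$ satisfies
\begin{equation}\label{parts}
 \int\vartheta(b)=-\int(\Curl\vartheta\times\omega)\cdot\eta .
\end{equation}
This gives $\dot\ell=L\eta$, $\dot W=\int(\beta(b)+Jp'u)=\int E\cdot\eta$, and the last assertion of
the lemma. It remains to prove \eqref{secondvar}. With $\dot\beta=Gb+\sum(L\eta)_iX^*\alpha_i$,
\[
 \dot E=-J\nabla(p'u)-\Curl\dot\beta\times\omega-j\times b
 +\Big(\eta\cdot\nabla E+\sum_kE_k\nabla\eta_k+sE\Big),
\]
where only $y$-components are kept and the bracket comes from the final pullback. By \eqref{Edef},
\begin{equation}\label{jsplit}
 j=\kappa\omega+Jp'y^\perp-E^\perp ,
\end{equation}
so $-(j\times b)\cdot\tilde\eta=\kappa\,\tilde\eta\wedge w+Jp's\tilde u-sE\cdot\tilde\eta$.
Integrating by parts and using \eqref{parts},
\begin{multline}\label{raw}
 \int\dot E\cdot\tilde\eta=L\eta\cdot L\tilde\eta+\int\Big(G(b,\tilde b)+\kappa\,\tilde\eta\wedge w
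 +Jp'(s\tilde u+\tilde su)+p'u\,\tilde\eta\cdot\nabla J\Big)\\
 +\int\Big(\eta\cdot\nabla E+\sum_kE_k\nabla\eta_k\Big)\cdot\tilde\eta .
\end{multline}
Since $J=\av J+DN$, we have
$\tilde\eta\cdot\nabla J=\av J'\tilde u+D(\tilde\eta\cdot\nabla N)-\tilde w\cdot\nabla N$. We move $D$
onto $u$ and use $Du=y\cdot w$ together with Lagrange's identity
\[
 (y\cdot w)(\tilde\eta\cdot\nabla N)=\tilde u\,(w\cdot\nabla N)-\pa_\theta N\;\tilde\eta\wedge w .
\]
The result is
\[
 \int p'u\,\tilde\eta\cdot\nabla J=\int p'\Big(\av J'u\tilde u-u\,\tilde w\cdot\nabla N
 -\tilde u\,w\cdot\nabla N+\pa_\theta N\;\tilde\eta\wedge w\Big).
\]
The total coefficient of $\tilde\eta\wedge w$ in \eqref{raw} is now $\kappa+p'\pa_\theta N$, whose
average is $\lambda$. Since $j$ is divergence-free, \eqref{jsplit} gives
$D(\kappa+p'\pa_\theta N)=\div E^\perp$. The coefficient therefore equals
$\lambda+D^{-1}\div E^\perp$, and \eqref{secondvar} follows.
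\end{proof}

Let $\mathcal Z$ stand for the Lie derivatives $\mathcal Z_\theta,\mathcal Z_\varphi$ along
$\pa_\theta,\pa_\varphi$, and put
\[
 \|f\|_{l,k}=\sum_{i\le l,\ |\gamma|\le k}\|\nabla^i\mathcal Z^\gamma f\| .
\]
The torus action preserves $\|\nabla^if\|$, so \eqref{dio} gives
$\|D^{-1}f\|_{l,k}\lesssim\|f\|_{l,k+\tau}$.

\begin{proof}[Proof of Lemma \ref{lem:H}]
For $\eta\in\cX$ we have $\eta=D^{-1}w+\av\eta$, where $\av\eta$ is the tangent gradient field with
divergence $\av s$. This formula extends to $H$ and proves the first statement. It also gives
\begin{equation}\label{recover}
 \|\eta\|_{l,k}\lesssim\|U\|_{l,k+\tau},\qquad
 \Big|\int h\cdot\eta\Big|\lesssim\|h\|_{0,\tau}\|\eta\|_H .
\end{equation}
On each disk write $\tilde\eta=\nabla\tilde f+(\nabla\tilde\chi)^\perp$, with $\pa_r\tilde f=0$ and
$\tilde\chi=0$ on the boundary. This decomposition is orthogonal and commutes with $D$. Hence
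\begin{equation}\label{hodge}
 \|\nabla\tilde f\|_{1,0}\lesssim\|\tilde s\|,\qquad \|D\tilde\chi\|_{1,0}\lesssim\|\tilde w\| .
\end{equation}
Since $(\nabla\tilde\chi)^\perp\wedge w=-\nabla\tilde\chi\cdot w$ and
$\div(\lambda w)=D(\lambda'u+\lambda s)$,
\begin{equation}\label{helicity}
 \int\lambda\,\tilde\eta\wedge w=\int\lambda\,\nabla\tilde f\wedge w-\int(\lambda'u+\lambda s)\,D\tilde\chi .
\end{equation}
Both bounds follow, because $\av{D\tilde\chi}=0$.

For compactness, complexify and decompose $H$ into Fourier components. These are orthogonal for
both the norm and the form. On a single component the form is compact, by \eqref{hodge},
\eqref{helicity} and Rellich's theorem. Its norm on the component $(m,n)$ is $O(|m|^{-1})$ by
\eqref{hodge} and \eqref{helicity}. It is also $O(|m\iota-n|^{-1})$, since
$\tilde\eta=D^{-1}\tilde w$. So these norms tend to zero as $|m|+|n|\to\infty$.
\end{proof}

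\section{Solvability of the penalized problem}\label{app:linear}

Here we prove Proposition \ref{prop:solve}, using the terminology of \cite{Ha82}. Recovering one
derivative in $y$ from the linearized equation costs $\tau+1$ angular derivatives. As in
\cite{NWW26}, we therefore count a transverse derivative as several angular ones. The magnetic
axis is handled by Lemma \ref{lem:divcurl}.

\subsection{Function spaces}
Let $\nu=\tau+2$. Identify $\Dd$ with a hemisphere of $S^2$, and let $\mathsf E$ be Seeley's
extension \cite{Se64} across the equator. It commutes with the torus action and is bounded on
every $H^l$. For $a\ge0$ define, componentwise,
\[
 |f|_a=\|\Lambda^a\mathsf Ef\|_{L^2(S^2\times S^1)},\qquad
 \Lambda=(1-\Delta_{S^2})^{1/2}+(-\pa_\theta^2-\pa_\varphi^2)^{\nu/2}.
\]
These norms are log-convex in $a$. Give $\nabla^i\mathcal Z^\gamma$ the \emph{weight}
$i+|\gamma|/\nu$. If $\pa$ is such an operator, of weight $a$, and $n$ is an integer, then
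\begin{equation}\label{norms}
 \|\pa f\|\lesssim|f|_a,\qquad \|\pa f\|_\infty\lesssim|f|_{a+3},\qquad
 |f|_n\lesssim\|f\|_{n,0}+\|f\|_{0,\nu n}.
\end{equation}
If $\pa,\pa'$ have weights $a,a'$ with $a+a'\le n$ and $a'\le n-1/\nu$, then \eqref{norms} and
log-convexity give
\begin{equation}\label{product}
 \|\pa\Gamma\,\pa'f\|\lesssim|\Gamma|_{a+3}|f|_{a'}\lesssim|\Gamma|_4|f|_{n-1/\nu}+|\Gamma|_{n+4}|f|_0 .
\end{equation}

With the norms $|\cdot|_n$, $C^\infty(Q)$ is a tame Fr\'echet space, as one sees from $\mathsf E$ and
the spectral projections of $\Lambda$ to the intervals $[e^k,e^{k+1})$. By the chain rule,
\eqref{norms} and log-convexity, smooth nonlinear differential operators are smooth tame maps. The
operators $\av\cdot$ and $D^{-1}$ are tame. So is $f\mapsto\av f'$, since
$\av f'(y)=\int_0^1(\pa_1^2\av f)(ty_1,y_2)\,dt$. The spaces $\cT,\cY,\cX$ are tame direct summands.
To project onto $\cT$, subtract $y$ times the harmonic extension of $y\cdot\eta|_{\pa Q}$. To project
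onto $\cY$, subtract the part of $\av\eta$ which is odd under the reflection $y\mapsto\bar y$.

Write $X=X_{\mu_*}\circ\Phi_\xi$ with $\xi\in\cT$ small, where \eqref{chart} is applied on each disk.
Let $\Gamma$ be the list of coefficients of $\hat q$: the entries of $\mathfrak q$, the forms
$X^*\alpha_i$, and $\lambda,\lambda'$. Then $E$ and $\Gamma$ are smooth tame functions of $(\xi,c,\mu)$.
By Lemma \ref{lem:H}, on a neighborhood $\mathcal U$ of $(0,0,\mu_*)$ the form $\hat q$ is uniformly
coercive and $|\Gamma|_4$ is bounded.

\subsection{The linearized equation}

\begin{lemma}\label{lem:divcurl}
Let $A$ be a smooth field of positive definite symmetric $3\times3$ matrices on $Q$ and let
$n\geq1$. Suppose $v=(w,s)$ and $(\sigma,\varpi)=Av+e$, where $w,\sigma$ are planar and $\av w=0$.
Put $\sigma^\circ=\sigma-\av\sigma$. Assume that for every $k$ the norms
$\|(v,\div w,\curl\sigma^\circ)\|_{n-1,k}$ and $\|(\varpi,e)\|_{n,k}$ are finite. Then
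$\|v\|_{n,k}<\infty$ for every $k$, and
\begin{equation}\label{divcurl}
 \|\nabla^nv\|\lesssim\|(\div w,\curl\sigma^\circ)\|_{n-1,0}+\|(\varpi,e)\|_{n,0}
 +\|(w,\sigma)\|_{n-1,1}+\|[\nabla^n,A]v\| .
\end{equation}
The constant depends only on $n$ and on upper and lower bounds for $A$.
\end{lemma}

\begin{proof}
Suppose first that everything is smooth. Let $S$ be the right side of \eqref{divcurl} and
$V=\|\nabla^nv\|$. Splitting $1=|y|^2+(1-|y|^2)$ and integrating the second part by parts gives,
for functions $f_1,f_2$,
\[
 \int\nabla f_1\wedge\nabla f_2=\int\big((y\cdot\nabla f_1)\,\pa_\theta f_2
 -(y\cdot\nabla f_2)\,\pa_\theta f_1+2f_1\pa_\theta f_2\big).
\]
For planar fields $a,a'$,
\[
 \nabla a:\nabla a'=\div a\,\div a'+\curl a\,\curl a'-\nabla a_1\wedge\nabla a'_2+\nabla a_2\wedge\nabla a'_1 .
\]
Apply these identities to the derivatives of order $n-1$ of $\sigma^\circ$ and $w$. Averaging is
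an orthogonal projection for $\|\nabla^n\cdot\|$, and $\av w=0$. Since also
$\|\nabla^n\sigma\|\lesssim V+S$, we get
\[
 \Big|\int\nabla^n\sigma\cdot\nabla^nw\Big|=\Big|\int\nabla^n\sigma^\circ\cdot\nabla^nw\Big|\lesssim S(V+S).
\]
Therefore
\[
 V^2\lesssim\int A\nabla^nv\cdot\nabla^nv
 =\int\nabla^n\sigma\cdot\nabla^nw+\int\nabla^n\varpi\cdot\nabla^ns
 -\int(\nabla^ne+[\nabla^n,A]v)\cdot\nabla^nv\lesssim S(V+S),
\]
which proves \eqref{divcurl}. No boundary condition was used.

In general, let $\mathsf M_\delta f(y)=\int f((1-\delta)y+\delta z)\varrho(z)\,dz$, where $\varrho$ is a
radial mollifier supported in $\Dd$. This operator commutes with the torus action, and
$\nabla\mathsf M_\delta=(1-\delta)\mathsf M_\delta\nabla$. Friedrichs' commutator estimate gives
$\|[\mathsf M_\delta,A]v\|_{n,0}\lesssim_A\|v\|_{n-1,0}$ uniformly in $\delta$. Apply \eqref{divcurl} to
$\mathsf M_\delta v$, with $e$ replaced by $\mathsf M_\delta e+[\mathsf M_\delta,A]v$, and let
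$\delta\to0$. This shows that $\|v\|_{n,0}<\infty$. The commutator then tends to zero in
$\|\cdot\|_{n,0}$, so \eqref{divcurl} holds for $v$. Finally, $\mathcal Z^\gamma v$ satisfies a system
of the same form, in which $e$ is replaced by $\mathcal Z^\gamma e+[\mathcal Z^\gamma,A]v$. Induction
on $|\gamma|$ completes the proof.
\end{proof}

\begin{lemma}\label{lem:tame}
For $(\xi,c,\mu)\in\mathcal U$ and $h\in\cY$ there is a unique $\eta\in\cX$ with
$\hat q(\eta,\tilde\eta)=\int h\cdot\tilde\eta$ for all $\tilde\eta\in\cT$. Uniformly on $\mathcal U$,
\begin{equation}\label{tame}
 |\eta|_{n-1}\lesssim_n|h|_{n+1}+|\Gamma|_{n+4}|h|_1,\qquad n\ge1 .
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{recover} and coercivity, there is a unique $\eta\in H$ which solves the equation for
$\tilde\eta\in\cX$, and $|U|_0\lesssim|h|_1$. Both sides vanish for $\tilde\eta=\gamma(\psi)y^\perp$,
since $\av w=0$ and $h\in\cY$. So the equation holds on $\cT$. Put
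\[
 S_n=|U|_{n-1/\nu}+|h|_{n+1}+|\Gamma|_{n+4}|h|_1 .
\]

\noindent\textbf{Step 1: Angular derivatives.} The torus acts isometrically on $H$. A translate of
$\eta$ solves the problem with translated coefficients and data, and this coercive problem depends
smoothly on the translation. Hence $\mathcal Z^\gamma\eta\in H$ for all $\gamma$, and we may
differentiate the equation:
\[
 \hat q(\mathcal Z^\gamma\eta,\tilde\eta)=\int\mathcal Z^\gamma h\cdot\tilde\eta
 -\sum_{0\ne\gamma'\le\gamma}\binom{\gamma}{\gamma'}
 (\mathcal Z^{\gamma'}\hat q)(\mathcal Z^{\gamma-\gamma'}\eta,\tilde\eta).
\]
Here $\mathcal Z^{\gamma'}$ falls on the coefficients. The term containing $\lambda$ drops out of the
sum, as $\lambda$ is invariant. Let $|\gamma|\le\nu n$ and $\tilde\eta=\mathcal Z^\gamma\eta$. We
estimate the terms coming from $\mathfrak q$ by \eqref{product}. In those coming from
$L\eta\cdot L\tilde\eta$, we move the derivatives from $b$ to $X^*\alpha_i$ and use log-convexity.
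This gives
\begin{equation}\label{angular}
 \|U\|_{0,\nu n}\lesssim S_n .
\end{equation}

\noindent\textbf{Step 2: Derivatives in $y$.} Define $\sigma,\varpi,\vartheta$ by
\[
 \mathfrak q(U,\tilde U)+\sum_i(L\eta)_i\,X^*\alpha_i(\tilde b)
 =\sigma\cdot\tilde w+\varpi\tilde s+\vartheta\tilde u .
\]
Then $(\sigma,\varpi)=Av+e$, where $v=(w,s)$ and $Av\cdot\tilde v=G(b,\tilde b)$. The remainder $e$ is
a combination of $u$ and the numbers $(L\eta)_i$, with coefficients from $\Gamma$. In the sense of
distributions, the equation is
\begin{equation}\label{strong}
 \mathscr L\eta:=-D\sigma-\nabla\varpi+\vartheta y-\lambda w^\perp=h .
\end{equation}
Its curl is $-D(\curl\sigma+\lambda'u+\lambda s)=\pa_\theta\vartheta+\curl h$. Also, every planar
field satisfies $\nabla(y\cdot\eta)=(\div\eta)y+(\mathcal Z_\theta\eta)^\perp$. Therefore
\begin{equation}\label{four}
\begin{aligned}
 \nabla\varpi&=-D\sigma+\vartheta y-\lambda w^\perp-h, &\qquad \div w&=Ds,\\
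 \curl\sigma^\circ&=\av{\lambda'u+\lambda s}-(\lambda'u+\lambda s)-D^{-1}(\pa_\theta\vartheta+\curl h),
 &\qquad \nabla u&=sy+(\mathcal Z_\theta D^{-1}w)^\perp .
\end{aligned}
\end{equation}
The right sides involve $U$ only through angular derivatives, and cost at most $\tau+1$ of them.
Suppose that $\|U\|_{n-1,k}<\infty$ for all $k$; for $n=1$ this is Step 1. By \eqref{four}, $u$,
$\varpi$ and $e$ have finite norms $\|\cdot\|_{n,k}$, and Lemma \ref{lem:divcurl} gives the same
for $v$. So $U$ is smooth, and $\eta$ is smooth by \eqref{recover}. Each Fourier component of $\eta$
is, together with its divergence, an $L^2$ limit of fields in $\cX$. Hence $\eta\in\cX$.
\vspace{2mm}

\noindent\textbf{Step 3: The tame estimate.} Our choice of $\nu$ gives $n-1+(\tau+1)/\nu=n-1/\nu$.
Thus \eqref{product} and \eqref{four} imply
\[
 \|(\div w,\curl\sigma^\circ)\|_{n-1,0}+\|(\varpi,u)\|_{n,0}+\|(w,\sigma)\|_{n-1,1}
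 +\|[\nabla^n,A]v\|\lesssim S_n .
\]
By \eqref{product} again, $\|e\|_{n,0}\lesssim\|u\|_{n,0}+S_n$. So \eqref{divcurl} gives
$\|U\|_{n,0}\lesssim S_n$. Together with \eqref{angular} and \eqref{norms}, this yields
$|U|_n\lesssim S_n$. We absorb $|U|_{n-1/\nu}$ by interpolating between $|U|_n$ and $|U|_0$.
Finally $|\eta|_{n-1}\lesssim|U|_n$ by \eqref{recover}.
\end{proof}

Thus $\mathscr L:\cX\to\cY$ is a smooth tame family of bijections whose inverses satisfy tame
estimates. The inverses depend continuously on $(\xi,c,\mu)$, by \eqref{tame} and the identity
$\mathscr L_1^{-1}-\mathscr L_2^{-1}=\mathscr L_1^{-1}(\mathscr L_2-\mathscr L_1)\mathscr L_2^{-1}$.
A continuous tame family of inverses of a smooth tame family is smooth tame
\cite[Part II, Theorem 3.1.1]{Ha82}.

\subsection{Proof of Proposition \ref{prop:solve}}
We use the Nash--Moser implicit function theorem with quadratic error.

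\begin{theorem}[{\cite[Part III, Theorem 3.3.1]{Ha82}}]\label{thm:NM}
Let $\mathcal E(f,\xi)$ be a smooth tame map between tame Fr\'echet spaces, defined near
$(f_0,\xi_0)$, with $\mathcal E(f_0,\xi_0)=0$. Suppose there are smooth tame maps
$\mathcal V(f,\xi)h$, linear in $h$, and $\mathcal Q(f,\xi)\{h,h'\}$, bilinear in $(h,h')$, such that
\[
 \pa_\xi\mathcal E(f,\xi)\,\mathcal V(f,\xi)h=h+\mathcal Q(f,\xi)\{\mathcal E(f,\xi),h\}
\]
for all $h$ and all $(f,\xi)$ near $(f_0,\xi_0)$. Then near $f_0$ there is a smooth tame map $\xi(f)$
with $\xi(f_0)=\xi_0$ and $\mathcal E(f,\xi(f))=0$.
\end{theorem}

\noindent\textbf{Step 1: Existence.} Take $f=(c,\mu)$, $\xi\in\cT$ and $\mathcal E=E\in\cY$. Given
$h\in\cY$, let $\eta=\mathscr L^{-1}h$. Define $\mathcal Vh$ pointwise by
\[
 (\pa_\xi\Phi_\xi)\,\mathcal Vh=\eta\cdot\nabla\Phi_\xi .
\]
The boundary identity after \eqref{chart} shows that $\mathcal Vh\in\cT$. Varying $\xi$ in this
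direction varies $X$ as in Lemma \ref{lem:var}, with displacement $\eta$. Hence
$\pa_\xi\mathcal E\,\mathcal Vh=h+\mathcal R(E,\mathscr L^{-1}h)$. The last term lies in $\cY$, because
the other two do. We may therefore take for $\mathcal Q\{h',h\}$ the projection of
$\mathcal R(h',\mathscr L^{-1}h)$ onto $\cY$. Theorem \ref{thm:NM} gives a smooth family
$X(c,\mu)$ of solutions of $E=0$, with $X(0,\mu_*)=X_{\mu_*}$.
\vspace{2mm}

\noindent\textbf{Step 2: The family contains the axisymmetric branch.} Write
$X(0,\mu)=X_\mu\circ\Phi$, and regard the disk component of $\Phi$ as complex-valued. As
$\mu\to\mu_*$, $\Phi\to{\rm id}$ in $C^\infty$. The function $\av{\bar y\Phi}/|y|^2$ is smooth and close
to $1$. Compose every $X(c,\mu)$ with the twist given by $\gamma=-\arg(\av{\bar y\Phi}/|y|^2)$. This
twist is smooth in $\mu$ and preserves the equation $E=0$. Afterwards $\av{\bar y\Phi}$ is real, that
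is, $\av{y^\perp\cdot\Phi}=0$. So $\Phi=\Phi_\eta$ with $\eta\in\cX$, and $\eta\to0$ in $C^\infty$ as
$\mu\to\mu_*$.

For $c=0$, $E$ vanishes both at $X_\mu$ and at $X_\mu\circ\Phi_\eta$. Taylor's formula and Lemma
\ref{lem:var} give $|\mathscr L\eta|_2\lesssim\|\eta\|_{H^k(Q)}^2$ for some fixed $k$, where
$\mathscr L$ is taken at $X_\mu$. By \eqref{tame} and interpolation,
\[
 \|\eta\|\lesssim\|\eta\|_{H^k(Q)}^2\lesssim\|\eta\|\,\|\eta\|_{H^{2k}(Q)} .
\]
Hence $\eta=0$ for $\mu$ near $\mu_*$, that is, $X(0,\mu)=X_\mu$. \qed

\end{document}
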